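\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\L{\mathcal{L}}
\def\d{\mathrm{d}}
\def\ddc{\mathrm{d}\mathrm{d}^c}
\def\db{\bar\partial}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\PP{\mathbb{P}}
\def\e{\varepsilon}
\def\f{\varphi}
\def\tr{\mathrm{tr}}

\begin{document}

\title[On Vaisman's conjecture]{On Vaisman's conjecture for locally conformally K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact locally conformally K\"ahler manifold of rank one never has the homotopy type of a compact K\"ahler manifold. The main step is a structure theorem: unless the homothety factor is one of finitely many algebraic numbers, the small end of the K\"ahler cover can be filled in bimeromorphically.
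\end{abstract}

\maketitle

\section{Introduction}

Let $(M,J)$ be a compact connected complex manifold of dimension $n\ge2$. A Hermitian metric on $M$ is \emph{locally conformally K\"ahler} (lcK) if its fundamental form satisfies
\[\d\Omega=\theta\wedge\Omega\]
for a closed $1$-form $\theta$, the \emph{Lee form}. Throughout the paper, $\theta$ is assumed not to be exact. On the smallest cover $X\to M$ where $\theta=-\d u$ for some function $u$, the form $\omega:=e^u\Omega$ is K\"ahler. It takes values in a flat line bundle $L$ over $M$. The structure has \emph{rank one} if $[\theta]$ is a real multiple of a rational class. The deck group is then generated by a homothety $\gamma$, with $\gamma^*\omega=\rho\,\omega$ and $\rho>1$.

A conjecture going back to I.~Vaisman \cite[Conjecture 2.1]{DO} predicts that such a manifold $M$ never has the topology of a compact K\"ahler manifold. Following G.~Kokarev \cite{K}, we understand this as a statement about homotopy types. The conjecture holds for surfaces. It also holds for Vaisman manifolds and, more generally, for lcK manifolds with potential, because their first Betti number is odd (see \cite{OV}). Kokarev approached it through harmonic maps, assuming that the metric is pluricanonical and that the K\"ahler manifold is locally symmetric. A.~and S.~Moroianu \cite{Mo} then showed that compact pluricanonical manifolds are Vaisman, so this approach gave no new case.

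Our main result imposes no differential condition on the metric, and no condition on the K\"ahler manifold.

\begin{theorem}\label{main}
A compact lcK manifold $M$ of rank one is not homotopy equivalent to any compact K\"ahler manifold. The same holds in arbitrary rank if the Dolbeault group $H^2(M,L)$ vanishes, or if $t\theta$ is the Lee form of an lcK metric for a sequence of numbers $t\ne1$ converging to $1$.
\end{theorem}

This does not settle the whole conjecture; the remaining case is described in the final section. Theorem \ref{main} comes from a general description of the \emph{small end} $u\to-\infty$ of $X$.

\begin{theorem}\label{fill}
Let $M$ be a compact lcK manifold of rank one, and assume that $\rho$ is not an eigenvalue of $\gamma^*$ on $H^3_c(X,\R)$. Then there exist a connected K\"ahler manifold $Y$, a smooth proper modification $\hat X\to X$ which is an isomorphism over some set $\{u>c\}$, and a holomorphic map $\Phi:\hat X\to Y$, with the following properties.
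\begin{enumerate}
\item[(a)] $\Phi$ identifies $\{u>c\}$ with the complement of a compact subset of $Y$, and maps the rest of $\hat X$ into this compact set.
\item[(b)] $\Phi$ is a proper modification over $Y\setminus E$, for some compact analytic set $E\subset Y$.
\item[(c)] Every relatively compact open subset of $Y$ carries a strictly plurisubharmonic function with analytic singularities, whose poles lie in a compact analytic subset of $Y$.
\end{enumerate}
\end{theorem}

The $\Q[\gamma^{\pm1}]$-module $H^3_c(X,\Q)$ is finitely generated. The hypothesis therefore excludes only finitely many algebraic values of $\rho$, which depend only on the topology of the cover. It cannot be dropped: on the Inoue surfaces of type $S^0$, every point of $X$ lies on a relatively compact entire curve, and this is incompatible with (c). The link between the two theorems is the following obstruction.

\begin{theorem}\label{cup}
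Under the assumptions of Theorem \ref{fill}, let $n\ge3$, and let $a_1,\dots,a_m\in H^*(M,\R)$ be classes of degree $1$ or $2$, of total degree $2n-1$. Then $[\theta]\cup a_1\cup\dots\cup a_m=0$.
\end{theorem}

The closest earlier result to Theorem \ref{fill} is due to L.~Ornea and M.~Verbitsky (see \cite{OV}): if $\omega$ has a positive automorphic potential and $n\ge3$, then $X$ becomes a Stein space after adding one point. The potential provides compact strictly pseudoconvex hypersurfaces, which are not available here. On surfaces, the relation between twisted cohomology and deformations of the Lee class was studied by Apostolov and Dloussky \cite{AD}. Theorem \ref{cup} is modelled on the vanishing of cup products on links of isolated singularities \cite{DH}. Obstructions of a different kind were found recently in \cite{GO} and \cite{PSY}, where it is shown that $M$ carries no balanced metric.

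The idea of the proof is that, under the hypothesis on $\rho$, the form $\omega$ is a sum of compactly supported closed forms. Rounding their classes to integral ones gives a holomorphic line bundle on $X$ which is positive at the large end and almost trivial at the small end. In Section 3 we construct $Y$ from its sections. In Section 4 we use the infinite volume of the large end to produce plurisubharmonic (psh) functions on $Y$. In Section 5 we deduce that classes of degree at most two extend to $Y$, and this proves Theorems \ref{cup} and \ref{main}.

{\em Bibliographical remark.} The analysis on periodic ends is that of Taubes \cite{Ta}. It was applied to asymptotically trivial line bundles on cyclic covers of class VII surfaces in \cite{O}; see also \cite{Li}. The peak sections in Lemma \ref{sec} follow Tian \cite{Ti}. For the compactification of ends by $L^2$ methods, see \cite{MD} and the references there. The Cauchy--Schwarz argument in Lemma \ref{morse} is adapted from Chiose \cite{Ch} and Popovici \cite{Po}. Cohomological criteria for deforming lcK structures go back to Goto \cite{Go}.

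\section{Preliminaries on the K\"ahler cover}

We write $\ddc=\frac{i}{2\pi}\partial\db$. A form on $X$ has \emph{weight} $z\in\C$ if it is $e^{zu}$ times the pull-back of a form on $M$. Such forms are the forms on $M$ with values in a flat line bundle $L^z$, and $L=L^1$. The notation $H^q(M,L^z)$ always refers to Dolbeault cohomology. The first lemma holds in any rank.

\begin{lemma}\label{van}
For $z$ outside a closed discrete subset of $\C$, one has $H^q(M,L^z)=0$ for all $q$.
\end{lemma}

\begin{proof}
The operator $\tr_\Omega\ddc$ on $M$ has index zero. By the maximum principle, its kernel consists of the constants and its image contains no non-zero constant. Hence $\tr_\Omega\ddc u'$ is a constant $c_0$, for some $u'$ differing from $u$ by a function on $M$. Integrating $\d(e^{(1-n)u'}\d^cu'\wedge\omega^{n-1})$ over $M$ shows that $c_0>0$.

Let $\sigma\ne0$ be a holomorphic $q$-form of real weight $z$. At a maximum of $\log|\sigma|^2_\Omega-2zu'$ on $M$ we get $-C-2zc_0\le0$, where $C$ depends only on the Chern curvature of $\Omega$. So there is no such form for $z\ll0$. By Grauert's semicontinuity theorem, the weights of non-zero holomorphic forms make up a proper analytic subset of $\C$.

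The Laplacian $\Delta$ of $\omega$ maps $(0,q)$-forms of weight $z$ to $(0,q)$-forms of weight $z-1$. This gives a holomorphic family of elliptic operators of index zero on $M$. If $\sigma$ has weight $z$ with $2\,\mathrm{Re}\,z=q+1-n$, the density $\langle\Delta\sigma,\sigma\rangle\omega^n$ descends to $M$, and so does the usual integration by parts. Thus $\Delta\sigma=0$ implies $\d\sigma=0$, and $\bar\sigma$ is holomorphic. It follows that $\Delta$ is invertible for some $z$, hence for all $z$ outside a closed discrete set.

Finally, suppose that $\Delta$ is invertible in weight $z+1$ for all $q$, and let $\sigma=\Delta\tau$ be $\db$-closed of weight $z$. Then $\Delta\db\tau=0$, so $\db\tau=0$ and $\sigma=2\db\db^*\tau$.
\end{proof}

Assume now that the rank is one, and put $\ell:=\log\rho$, so that $u\circ\gamma=u+\ell$. We write $X_{<a}:=\{u<a\}$, and similarly for other ranges of $u$, and $\Sigma_a:=\{u=a\}$. Levels which serve as boundaries are chosen to be regular values. The notation $O(\cdot)$ refers to the norms, with respect to $\Omega$, of a form and of each of its derivatives.

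Call $w\in\R$ \emph{good} if Lemma \ref{van} applies on the whole line $\mathrm{Re}\,z=w$. Since $L^z$ depends only on $z$ modulo $2\pi i/\ell$, all $w$ outside a discrete set are good. Consider the $L^2$ norm on $X$ defined by $\Omega$ and the weight $e^{-2wu}$. Fourier series in the deck group decompose the corresponding Dolbeault complex into those of the bundles $L^z$ with $\mathrm{Re}\,z=w$. These form a compact family, so for good $w$ we obtain
\begin{equation}\label{floq}
\|\sigma\|\le C(\|\db\sigma\|+\|\db^*\sigma\|)
\end{equation}
for compactly supported $(0,q)$-forms. Hence $\db$ can be solved in this $L^2$ space. Interior elliptic estimates for the minimal solution give the following statement.

\smallskip
\noindent(S)\ \emph{Let $w$ be good, and let $\sigma$ be a closed real $2$-form such that $\sigma^{0,2}$ is $O(e^{wu})$ and has finite weighted $L^2$ norm. Then $\sigma-\d\xi$ has type $(1,1)$ for some real $1$-form $\xi=O(e^{wu})$. The bounds on $\xi$ are linear in those on $\sigma^{0,2}$.}
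\smallskip

Put $\sigma^{(j)}:=(\gamma^{-j})^*\sigma$. The map $\sigma\mapsto\sum_{j\in\Z}\rho^{tj}\sigma^{(j)}$ sends the compactly supported forms onto the forms of weight $t$. Its kernel is the image of the injective map $\gamma^*-\rho^t$. Writing $\d_{t\theta}:=\d-t\theta\wedge$, we get the exact sequence
\begin{equation}\label{les}
H^2_c(X)\xrightarrow{\gamma^*-\rho^t}H^2_c(X)\longrightarrow H^2(M,\d_{t\theta})\longrightarrow H^3_c(X)\xrightarrow{\gamma^*-\rho^t}H^3_c(X).
\end{equation}

Until the end of Section 4 we assume the hypothesis of Theorem \ref{fill}. By \eqref{les}, $\omega=\sum_j\rho^j\omega_0^{(j)}$ for some closed real form $\omega_0$ with compact support. Choose finitely many closed compactly supported forms $e_i$, representing classes from $H^2_c(X,\Z)$, such that $[\omega_0]=\sum r_i[e_i]$ with $r_i\in\R$. Then
\begin{equation}\label{dec}
\omega=\sum_{i,j}r_i\rho^je_i^{(j)}+\d\eta_0,
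\end{equation}
where $\eta_0$ has weight $1$. We fix a good $w\in(0,1)$ so close to $1$ that the closed form of weight $w$
\[\kappa:=\sum_j\rho^{wj}\omega_0^{(j)}\]
has positive definite $(1,1)$-part.

We shall use Demailly's regularization theorem (\cite{D}, \cite[Theorem 3.2]{DP}). Its proof glues finitely many local approximations, so it applies on relatively compact sets, in the following form.

\smallskip
\noindent(R)\ \emph{Suppose that $f$ is strictly psh, i.e.\ that $\ddc f$ dominates a Hermitian form. Then every relatively compact open set carries a strictly psh function $f'$ with analytic singularities. Its poles lie in the set where the Lelong number of $f$ is at least $\e$, for some $\e>0$.}
\smallskip

Here \emph{analytic singularities} means that, after finitely many blow-ups over the poles, $f'$ is locally a smooth function plus $\sum m_i\log|z_i|^2$ with $m_i\ge0$. In particular $e^{f'}$ is continuous.

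\section{Filling the small end}

Call a Hermitian holomorphic line bundle $\L$ on $X$ \emph{admissible of slope $k>0$} if it satisfies two conditions. First, near the small end it has a unitary frame whose connection form is $O(e^{wu})$. Second, its Chern form satisfies
\begin{equation}\label{adm}
\Theta=k\omega+O(e^{wu}),\qquad \Theta=\sum_{i,j}c_{ij}e_i^{(j)}+\d\eta,
\end{equation}
where $\eta=O(e^{wu}+e^u)$, and the numbers $c_{ij}=O(\rho^j)$ vanish for $j\ll0$. Admissibility is preserved by tensor products, by pull-back under powers of $\gamma$, and by quotients of positive slope.

Such bundles exist for every $k>0$. Given $j_0\in\Z$, set
\begin{equation}\label{zeta}
\zeta:=\sum_i\sum_{j\ge j_0}\lfloor kr_i\rho^j\rfloor e_i^{(j)}.
\end{equation}
Each $e_i^{(j)}$ is the Chern form of a unitary connection which is trivial outside a compact set. Let $\chi(u)$ vanish for $u\le0$ and equal $1$ for $u\ge1$. Then $\zeta+k\,\d(\chi\eta_0)$ is the Chern form of a unitary connection which is trivial near the small end. By \eqref{dec}, this form equals $k\omega+O(1)$. We can thus apply (S), and change the connection by a term $O(e^{wu})$ so that its curvature has type $(1,1)$. The result is an admissible bundle with $\Theta=\zeta+\d\eta$.

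\begin{lemma}\label{sec}
Let $\L$ be admissible. For $c$ large enough, every compact subset of $X_{\ge c}$ is embedded in projective space by finitely many holomorphic sections of $\L$ over $X$, whose norms tend to zero at both ends.
\end{lemma}

\begin{proof}
Define $L^2$ norms using $\Omega$ and the weight $e^{-2wu}$ on $X_{\le0}$, and using $\omega$ and the weight $1$ on $X_{\ge1}$. The resulting metric is complete.

Estimate \eqref{floq} holds for $\L$-valued $(0,1)$-forms supported near the small end, where the operator $\db$ of $\L$ is a small perturbation of order zero of the trivial one. It also holds near the large end, by the Bochner--Kodaira formula, since the curvature of $\L\otimes K_X^{-1}$ is asymptotic to $k\omega$. A partition of unity gives \eqref{floq} on $X$, up to an additional term $C\|\sigma\|_{L^2(K)}$ with $K$ compact. This implies that $\db$ has closed range on sections \cite[Section 3.1]{MM}. Denoting by $\mathcal H$ the space of $L^2$ holomorphic sections, we get
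\begin{equation}\label{dist}
\mathrm{dist}(s,\mathcal H)\le C\|\db s\|.
\end{equation}
By local elliptic estimates, elements of $\mathcal H$ tend to zero at both ends.

Let $x$ tend to the large end. Take charts of uniform size centred at $x$, dilate them by $e^{u(x)/2}$, and make a linear change of coordinates. Then $k\omega$ and $\Theta$ converge smoothly on compact subsets of $\C^n$ to $\ddc|z|^2$. In suitable holomorphic frames, the metric of $\L$ therefore converges to $e^{-|z|^2}$. Cut off the local sections $1,z_1,\dots,z_n$ at a radius which tends slowly to infinity. Their $\db$ tends to zero in $L^2$, so by \eqref{dist} they are $L^2$-close to elements $s_0^x,\dots,s_n^x$ of $\mathcal H$.

These sections embed the $\omega$-ball around $x$ of any fixed radius, once $u(x)$ is large. Moreover, $|s_0^x(x)|\to1$, while $|s_0^x(y)|\to0$ if $u(x)$, $u(y)$ and the distance from $x$ to $y$ all tend to infinity. Hence $\mathcal H$ has no base points and separates points and tangent vectors on $X_{\ge c}$, for $c$ large. On a compact set, finitely many sections suffice.
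\end{proof}

The next lemma shows that the small end contributes no boundary terms.

\begin{lemma}\label{stokes}
Let $\psi:X_{\le a}\to[-\infty,\infty)$ be continuous, finite on $\Sigma_a$, and tend to $-\infty$ at the small end. Suppose that $\psi$ is smooth on $W:=\{\psi>-\infty\}$, and that $\Xi:=C\kappa^{1,1}+\ddc\psi>0$ there for some $C>0$. Then $\int_W\Xi^n<\infty$. Moreover, $\int_W\d\tau=0$ for every smooth $(2n-1)$-form $\tau$ on $W$ which vanishes near $\Sigma_a$ and has $|\tau|_\Xi$ and $|\d\tau|_\Xi$ bounded.
\end{lemma}

\begin{proof}
Fix a smooth convex function $h$, constant for $t\le-4$ and equal to $t$ for $t\ge-1$, with $h''>0$ in between. Put $h_R(t):=Rh(t/R)$. The closed form $\Xi_R:=C\kappa+\ddc h_R(\psi)$ is smooth on $X_{\le a}$, and equals $C\kappa$ near the small end. By Stokes' theorem, $\int\Xi_R^n$ is finite and independent of $R\gg0$. We have
\[\Xi_R^{1,1}\ge h_R'(\psi)\,\Xi+h_R''(\psi)\,\d\psi\wedge\d^c\psi\ge0.\]
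Also $\Xi_R^n\ge(\Xi_R^{1,1})^n$, because the powers of $\kappa^{2,0}\wedge\kappa^{0,2}$ are positive forms. Consequently
\[\int_W\Xi^n<\infty,\qquad\int_{\{-3R<\psi<-2R\}}|\d\psi|^2_\Xi\,\Xi^n\le C'R.\]
Let $\chi$ vanish for $t\le-3$ and equal $1$ for $t\ge-2$. The functions $\chi(\psi/R)$ have compact support in $W$ and tend to $1$, and their differentials tend to zero in $L^2(\Xi)$. It remains to apply Stokes' theorem to $\chi(\psi/R)\tau$.
\end{proof}

\begin{proposition}\label{Y}
There exist a connected K\"ahler manifold $(Y,\omega_Y)$ and a map $\Phi:\hat X\to Y$ as in Theorem \ref{fill}\,{\rm(a)}, such that almost every point of $Y$ has exactly one preimage. Moreover, there exist an admissible bundle $\L$, with Chern form $\Theta$, and a continuous function $\psi_0:X\to[-\infty,\infty)$, such that
\begin{equation}\label{omY}
\Phi^*\omega_Y=\Theta+\ddc\psi_0\qquad\text{on }W:=\{\psi_0>-\infty\}.
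\end{equation}
The set $W$ has full measure and contains $X_{>c}$, and $\psi_0$ and $\Phi$ are smooth on it. The function $\psi_0$ tends to $-\infty$ at the small end and is constant near the large end.
\end{proposition}

\begin{proof}
\emph{Step 1: analytic images.} Take an admissible $\L$ and large numbers $c<c'$, so that $\Theta>0$ on $X_{\ge c}$. By Lemma \ref{sec}, there are sections $s=(s_0,\dots,s_N)$ defining a meromorphic map $\Phi:X\dashrightarrow\PP^N$ which embeds the collar $\{c-1\le u\le c'+2\}$. For $\psi:=\log|s|^2$ we have $\Phi^*\omega_{FS}=\Theta+\ddc\psi$ off the base locus.

Let $a\in\{c,c'\}$. For large $C$, Lemma \ref{stokes} applies to $\psi$, with $\Xi\ge\Phi^*\omega_{FS}$. Thus the current $Z_a:=\Phi_*[X_{<a}\cap\{s\ne0\}]$ has finite mass and is closed in $\PP^N\setminus\Phi(\Sigma_a)$. It is positive of bidimension $(n,n)$. By the area formula it is rectifiable, and its multiplicity is almost everywhere the number of preimages. King's theorem \cite{Ki} states that a closed positive locally rectifiable current is a positive holomorphic chain. So $Z_a$ is such a chain in $\PP^N\setminus\Phi(\Sigma_a)$. Let $|Z_a|$ denote its support there.

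\emph{Step 2: separating the sheets.} Put $A:=\{c<u<c'\}$. We arrange that $|Z_c|$ contains no component of $\Phi(A)$. Suppose that it contains $\Phi(A')$, for a component $A'$ of $A$. Near a general point $\Phi(x)$ with $x\in A'$, we then have $Z_c=m[\Phi(A')]$. We may choose $x$ so that $\Phi(x)$ has exactly $m$ preimages $x_1,\dots,x_m$ in $X_{<c}\cap\{s\neq0\}$, and $\Phi$ is an immersion at each of them. Almost every nearby point of $\Phi(A')$ then has all its preimages in this set close to the $x_i$.

For large $j$, the bundle $(\gamma^j)^*\L$ has finitely many sections which separate $x$ from each $x_i$, and have no common zero at the $x_i$ or on the collar. Replace $\L$ by $\L\otimes(\gamma^j)^*\L$, and $s$ by the system of all products. For the new map, almost no point near $x$ shares its image with a point of $X_{<c}$. Hence $\Phi(A')\not\subset|Z_c|$. This property persists under further replacements of the same kind, and $A$ has finitely many components.

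\emph{Step 3: gluing.} Let $V_a$ be the normalization of $|Z_a|$. The compact sets $\Phi(\Sigma_c)$ and $\Phi(\Sigma_{c'})$ are disjoint. Over the complement of their union we have $Z_{c'}=Z_c+[\Phi(A)]$, and hence $V_{c'}=V_c\sqcup A$ by Step 2. Glue $V_c$ and $V_{c'}$ along their common part. This gives a normal complex space $Y_0$ and a map $p:Y_0\to\PP^N$ with finite fibres.

The space $Y_0$ is Hausdorff, since $p$ separates the points of $V_c\setminus V_{c'}$ from those of $V_{c'}\setminus V_c$. The restriction of $p$ to $Y_0\setminus A$ is proper over each of the two open sets $\PP^N\setminus\Phi(\Sigma_a)$. These sets cover $\PP^N$, so $Y_0\setminus A$ is compact. A sequence in $A$ along which $u\to c'$ has no limit in $Y_0$. We can therefore attach $X_{>c}$ to $Y_0$ along $A$, and obtain a normal complex space $Y_1$.

Let $\hat X\to X$ resolve the base ideal of $s$ on $X_{<c}$. Since $\Phi$ is generically an immersion, it lifts uniquely to the normalizations. The lifts define a holomorphic map $\hat X\to Y_1$ which satisfies (a). Its image is dense, so $Y_1$ is connected. The number of preimages of a point of $Y_1$ agrees almost everywhere with a locally constant function, given by the multiplicities of the chains. This function equals $1$ on $A$, hence everywhere.

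The singular set of $Y_1$ is compact. Let $Y\to Y_1$ be a resolution by finitely many blow-ups over this set. After a further modification of $\hat X$, the map lifts to $\Phi:\hat X\to Y$.

\emph{Step 4: the K\"ahler form.} The map $p$ is locally finite and is an embedding on $A$. The usual construction of K\"ahler forms on finite covers and on blow-ups therefore gives a K\"ahler form on the part of $Y$ over $Y_0$. Off the exceptional divisor, this form equals $p^*\omega_{FS}+\ddc\lambda$. Here $\lambda$ has compact support, is smooth off the exceptional divisor, and tends to $-\infty$ along it.

To extend the form, let $\chi(u)$ equal $1$ for $u\le c'+1$ and $0$ for $u\ge c'+2$. Put $\psi_1:=\psi$ on $X_{\le c'}$, and
\[\psi_1:=(1-\e)h_R(\psi)+\e\chi\psi\qquad\text{on }X_{\ge c'},\]
where $R$ is so large that $h_R(\psi)=\psi$ on the collar. On $X_{\ge c'}$ the form $\Theta+\ddc h_R(\psi)$ is semipositive, and it is positive on the collar. The form $\Theta+\ddc(\chi\psi)$ is positive beyond the collar. Hence $\Theta+\ddc\psi_1>0$ on $X_{\ge c'}$ for small $\e$. Since $|s|\to0$ at both ends, $\psi_0:=\psi_1+\lambda\circ\Phi$ has the required properties.
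\end{proof}

For $a>c$ we write $Y_{<a}:=Y\setminus X_{\ge a}$, and $Y_{\le a}$ for its closure, which is compact. Let $\sigma$ be a smooth $1$-form or $2$-form on $X$ which is $O(e^{wu})$ near the small end. Then $\sigma$ is bounded with respect to $\kappa^{1,1}$ on each $X_{\le a}$. Apply Lemma \ref{stokes} to $\psi_0$, with $C$ so large that $\Xi\ge\kappa^{1,1}+\Phi^*\omega_Y$. It shows that $\tau\mapsto\int_W\sigma\wedge\Phi^*\tau$ defines a current $\Phi_*\sigma$ on $Y$ with $L^1_{loc}$ coefficients, and that
\begin{equation}\label{push}
\d\Phi_*\sigma=\Phi_*\d\sigma
\end{equation}
when $\sigma$ is a $1$-form or a closed $2$-form.

\section{Proof of Theorem \ref{fill}}

It remains to prove (b) and (c). We first construct psh functions on the non-compact subvarieties of $Y$.

\begin{lemma}\label{morse}
Let $S\subset Y$ be a closed irreducible non-compact analytic set. Let $\pi:Z\to S$ be a resolution, and put $\alpha:=\pi^*\omega_Y$. For every compact $K\subset Y$ there is a quasi-psh function $\f$ on $Z$ with $\ddc\f\ge\alpha$ near $\pi^{-1}(K)$.
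\end{lemma}

\begin{proof}
Let $d:=\dim S$ and $\delta:=1/(2d)$. Choose $\chi\in C^\infty_c(Y)$ with $0\le\chi\le2$ and $\chi=2$ near $K$.

Near the large end we have $\omega_Y=\Theta$. Splitting the form $\eta$ in \eqref{adm} by a periodic partition of unity, we can write $\omega_Y=\sum_j\Theta_j$ there. The forms $\Theta_j$ are closed, supported in $\{|u-j\ell|\le C\}$, and uniformly bounded with respect to $\omega_Y$. Let $b_j$ equal $1$ up to a large index, and then decrease to $0$ in finitely many very small steps. The closed form $\beta:=2\omega_Y-2\sum_j(1-b_j)\Theta_j$ has compact support, and
\begin{equation}\label{beta}
\beta^{1,1}+\delta\omega_Y\ge\chi\omega_Y.
\end{equation}

We pull $\beta$ and $\chi$ back to $Z$, and put $C_0:=\int_Z\alpha^{d-1}\wedge\beta$. Unit balls near the large end are almost Euclidean, so Lelong's lower bound for volumes gives $\int_Z\alpha^d=\infty$. Choose a compact set $K'\subset Z$ which contains the supports of $\beta$ and $\chi$ and satisfies $\delta\int_{K'}\alpha^d\ge C_0$.

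Write $\alpha_\f:=\alpha+\ddc\f$, and fix a smooth compactly supported probability measure $\mu_0$ on $Z$. For $C_1>0$ the set
\[\mathcal C:=\Big\{\f\text{ quasi-psh}\ :\ \f\le0,\ \alpha_\f\ge0,\ \int\f\,\d\mu_0=-C_1\Big\}\]
is convex and compact in $L^1_{loc}$. By the compactness of families of quasi-psh functions, we can take $C_1$ so large that every $\f\in\mathcal C$ is negative on $K'$.

We look for $\f\in\mathcal C$ with $\alpha_\f\ge\chi\alpha$. By the Hahn--Banach theorem, it suffices to show that
\[\max_{\f\in\mathcal C}\int\alpha_\f\wedge G\ge\int\chi\alpha\wedge G\]
for every smooth positive $(d-1,d-1)$-form $G$ with compact support. By approximation, we may replace the right-hand side by $\int V>0$. Here $V:=\chi'\alpha\wedge G$, and $0\le\chi'\le\chi$ is smooth with support in $\{\alpha^d>0\}$.

For $s,\lambda>0$, consider the bounded quasi-psh functions $\f\le0$ satisfying
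\begin{equation}\label{MA}
\alpha_\f\ge0,\qquad\alpha_\f^d\ge se^{\lambda\f}V.
\end{equation}
Very negative constants are among them. By \cite{BT}, their regularized upper envelope $\f_s$ also satisfies \eqref{MA}. The corresponding Dirichlet problem is solvable on small balls \cite{Ce}. The usual balayage argument then shows that $\alpha_{\f_s}^d=se^{\lambda\f_s}V$ on the open set $\{\f_s<0\}$.

Let $\hat\alpha$ be the absolutely continuous part of $\alpha_{\f_s}$. Then
\begin{equation}\label{ac}
\hat\alpha^d\ge se^{\lambda\f_s}V,\qquad\hat\alpha^{d-1}\wedge\alpha\le\alpha_{\f_s}^{d-1}\wedge\alpha.
\end{equation}
The first inequality follows from the mixed Monge--Amp\`ere inequality \cite{Di}, applied locally to $\alpha_{\f_s}$ and a countable dense set of constant positive forms. The second follows from local convolution and Fatou's lemma.

We have $\f_s=0$ for small $s$, and $\f_s-\lambda^{-1}\log(s'/s)\le\f_{s'}\le\f_s$ for $s'>s$. So $\int\f_s\,\d\mu_0$ is continuous in $s$. It tends to $-\infty$ as $s\to\infty$. Indeed, otherwise $\f_s$ would decrease to a locally integrable function and $\alpha_{\f_s}$ would have locally bounded mass, contradicting the first inequality in \eqref{ac}. We can therefore choose $s$ so that $\f:=\f_s$ belongs to $\mathcal C$.

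Let $\varrho\ge0$ be a smooth function on $Y$ which equals $u$ near the large end. Then $\ddc\varrho\le C\omega_Y$. Since $\f$ is bounded, the set $\{\f<-\e\varrho\}$ is relatively compact in $Z$. For $Q=\alpha^i\wedge\alpha_\f^{d-1-i}$ and small $\e$, the comparison principle gives
\[(1-C\e)\int_{\{\f<-\e\varrho\}}\alpha\wedge Q\le\int_{\{\f<-\e\varrho\}}\alpha_\f\wedge Q.\]
Letting $\e\to0$ and iterating, we get
\[\frac{C_0}\delta\le\int_{\{\f<0\}}\alpha^d\le\int_{\{\f<0\}}\alpha\wedge\alpha_\f^{d-1}\le\int_{\{\f<0\}}\alpha_\f^d\le s\int V.\]
By Stokes' theorem, $\int\alpha_\f^{d-1}\wedge\beta=C_0$. Together with \eqref{beta}, this yields
\begin{equation}\label{mixed}
\int\chi\,\alpha\wedge\alpha_\f^{d-1}\le C_0+\delta\int_{K'}\alpha\wedge\alpha_\f^{d-1}\le\frac sd\int V.
\end{equation}

Diagonalizing $\hat\alpha$ gives the pointwise inequality between densities
\[(\hat\alpha\wedge G)\,(\chi'\alpha\wedge\hat\alpha^{d-1})\ge\frac1d\,\hat\alpha^d\,V\ge\frac sd\,e^{\lambda\f}V^2.\]
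From the Cauchy--Schwarz inequality, \eqref{ac} and \eqref{mixed} we infer
\[\int\alpha_\f\wedge G\cdot\int V\ge\Big(\int e^{\lambda\f/2}V\Big)^2.\]
Finally, $e^{\lambda\f/2}\ge1+\lambda\f/2$, and $\int\f V$ is bounded on $\mathcal C$. Letting $\lambda\to0$ proves the required inequality.
\end{proof}

\begin{lemma}\label{exact}
Let $\nu$ be a smooth $\d$-exact real $(1,1)$-form on $Y$. For every compact $K\subset Y$ and every $\e_0>0$, there is a smooth function $f$ with $\ddc f\ge\nu-\e_0\omega_Y$ on $K$.
\end{lemma}

\begin{proof}
Suppose not. The Hahn--Banach theorem then gives a non-zero positive current $T$ of bidimension $(1,1)$, supported in $K$, such that
\begin{equation}\label{HB}
\ddc T=0,\qquad\langle T,\nu\rangle\ge\e_0\mu(K)>0,\qquad\text{where }\mu:=T\wedge\omega_Y.
\end{equation}

We shall use the following gluing twice. Let $S\subset Y$ be a closed analytic set, let $f$ be smooth near $S\cap K$, and let $\e>0$. Near $K$ there is a quasi-psh function $q$ with logarithmic poles along $S$, smooth elsewhere \cite[Lemma 2.1]{DP}. Let $\tilde f$ be a regularized maximum of $f$ and $\e'q+C$, with $\e'$ small and $C$ large. It is smooth near $K$, and equals $f$ near $S\cap K$. At each point of $K$,
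\begin{equation}\label{glue}
\ddc\tilde f\ge t\,\ddc f-(1-t)\e\omega_Y\qquad\text{for some }t\in[0,1],
\end{equation}
with $t=0$ outside any prescribed neighbourhood of $S\cap K$. If $S=Y$, we take $\tilde f=f$.

We claim that $\mu$ is carried by a countable union of compact analytic sets. If not, remove such a union of maximal measure. The remaining measure $\mu'$ is non-zero and vanishes on all compact analytic sets. Let $S$ be a closed irreducible analytic set of least dimension with $\mu'(S)>0$. It is not compact, and its proper closed analytic subsets are $\mu'$-negligible.

Apply (R) to the function given by Lemma \ref{morse}. Before and after doing so, add small quasi-psh functions with logarithmic poles over the singular set of $S$. We obtain a function $f_1$ on a neighbourhood of $S\cap K$ in $S$. It tends to $-\infty$ along a closed set containing the singularities of $S$, and is smooth and strictly psh elsewhere. By Siu's theorem on Lelong numbers, its poles lie in a proper closed analytic subset of $S$. So $f_1$ is finite on a compact set $K_0\subset S\cap K$ with $\mu(K_0)>0$.

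For large $R$, the function $h_R(f_1)$ is smooth and psh on $S$, strictly psh near $K_0$, and constant near the singular set. Extend it smoothly to a neighbourhood of $S\cap K$ in $Y$, keeping it constant near the singular set. Then add a large multiple of $\sum\chi_i^2|g_i|^2$, where the $g_i$ are systems of local generators of the ideal of $S$ and the $\chi_i$ form a partition of unity. The resulting function $f$ satisfies $\ddc f\ge-\e\omega_Y$ near $S\cap K$, and $\ddc f\ge c_1\omega_Y$ on $K_0$, with $c_1>0$ independent of $\e$. By \eqref{glue},
\[0=\langle T,\ddc\tilde f\rangle\ge c_1\mu(K_0)-\e\mu(K).\]
This is absurd for small $\e$, and the claim follows.

Now let $S$ be any compact analytic set, and put $\beta:=\e\omega_Y-\nu$. Since $\nu$ is exact, we have $\int_{S'}\beta^i\wedge\omega_Y^{\dim S'-i}>0$ for every irreducible $S'\subset S$ and $1\le i\le\dim S'$. By the singular Demailly--P\u aun theorem of Collins and Tosatti \cite{CT}, these inequalities imply that $\beta+\ddc f>0$ near $S$ for some smooth $f$. Using \eqref{glue} again, we get
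\[0=\langle T,\ddc\tilde f\rangle\ge\langle T,\nu\rangle-\e\mu(K)-C\mu(K\setminus S),\]
where $C$ depends only on $\nu$ and $K$. By the claim, the last two terms can be made arbitrarily small. This contradicts \eqref{HB}.
\end{proof}

\begin{proof}[Proof of {\rm(c)}]
Fix $a>c$. By \eqref{push}, $\Phi_*\omega$ is a closed positive $(1,1)$-current. Write it as $\nu_1+\ddc\f_1$ with $\nu_1$ smooth, and choose $\e>0$ such that $\e\nu_1\le\frac14\omega_Y$ on $Y_{\le a}$.

Let $k$ be the slope of the bundle $\L$ of Proposition \ref{Y}. Construct an admissible bundle $\L'$ of slope $k+1$ as in \eqref{zeta}, with Chern form $\Theta'=\zeta+\d\eta$ and with $j_0$ large. The form $\zeta$ is $O(e^u)$ uniformly in $j_0$, and vanishes for $u\le j_0\ell-C$. If we fix a good $w'>1$, its norms with weight $w'$ therefore tend to zero as $j_0\to\infty$. So for large $j_0$, (S) gives a closed $(1,1)$-form $\beta=\zeta-\d\xi$, with $\xi=O(e^{w'u})$, such that
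\[-\e\omega\le\beta\le\e\omega\qquad\text{on }X_{\le a}.\]
By \eqref{push}, the $(1,1)$-current $\Phi_*(\Theta'-\beta)$ is exact on $Y$. We write it as $\nu_0+\ddc\f_0$, where $\nu_0$ is smooth and exact and $\f_0$ is a distribution.

The bundle $\L'\otimes\L^{-1}$ is admissible. By Lemma \ref{sec}, it has finitely many sections $t=(t_i)$ which tend to zero at the small end and have no common zero on $\Sigma_b$, for some $b>a$. Put $F:=\psi_0+\log|t|^2$. From \eqref{omY} we get
\[\ddc h_R(F)\ge h_R'(F)\,(\Phi^*\omega_Y-\Theta').\]
On each $X_{\le a'}$, the function $h_R(F)$ is constant outside a compact subset of $W$. We may therefore push this inequality forward, viewing $F$ as a function defined almost everywhere on $Y$. As $R\to\infty$, the functions $h_R(F)$ decrease to $F$, and their Laplacians are bounded below by a fixed $L^1_{loc}$ function. Hence $F\in L^1_{loc}(Y)$ and
\[P:=\Phi_*\Theta'+\ddc F\ge\omega_Y.\]

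Consider the current
\[Q:=P+\Phi_*(\e\omega-\beta)=\nu_0+\e\nu_1+\ddc(F+\f_0+\e\f_1).\]
On $Y_{<a}$ it satisfies $\omega_Y\le Q\le P+2\e\Phi_*\omega$. Lemma \ref{exact} gives a smooth $f_0$ with $\ddc f_0\ge\nu_0-\frac14\omega_Y$ on $Y_{\le a}$. Then $f:=F+\f_0+\e\f_1+f_0$ satisfies $\ddc f\ge\frac12\omega_Y$ on $Y_{<a}$.

The Lelong numbers of $f$ are at most those of $P+2\e\Phi_*\omega$. This current is closed and positive on all of $Y$, and smooth near $\Sigma_b$. By Siu's theorem, the points of $Y_{<b}$ where its Lelong number is at least a given positive constant form a compact analytic set. Since $a$ is arbitrary, (R) finishes the proof.
\end{proof}

\begin{proof}[Proof of {\rm(b)}]
Let $\Lambda\subset Y$ be the compact set of limit points of $\Phi$ at the small end. Over $Y\setminus\Lambda$ the map $\Phi$ is proper and of degree one. It therefore suffices to show that $\Lambda$ lies in a compact analytic set.

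Take $f$ as in (c) on a neighbourhood of $\Lambda$. If $f\equiv-\infty$ on $\Lambda$, we are done. Otherwise let $y$ be a maximum point of $f$ on $\Lambda$. After a small smooth perturbation of $f$, it is the only one. The function $f\circ\Phi$ descends to a psh function $v$ near the small end of $X$, and the upper limit of $v$ at this end is $f(y)$.

Choose points $x_i$ tending to the small end with $v(x_i)\to f(y)$, and integers $j_i$ with $0\le u(\gamma^{j_i}x_i)\le\ell$. A subsequence of $v\circ\gamma^{-j_i}$ converges, in $L^1_{loc}$ and almost everywhere, to a psh function on $X$. The limit is at most $f(y)$, and it attains this value by Hartogs' lemma. It is therefore constant. It follows that $\Phi\circ\gamma^{-j_i}\to y$ almost everywhere.

Since $f$ is strictly psh, we can add a small logarithmic pole at $y$ and obtain a psh function $f'$. Let $v'$ be the corresponding function on $X$. The psh functions $v'\circ\gamma^{-j_i}$ are bounded above and tend to $-\infty$ almost everywhere, hence locally uniformly. By the maximum principle between the levels $-j_i\ell$, the function $v'$ tends to $-\infty$ at the small end. As $e^{f'}$ is continuous, we conclude that $\Lambda\subset\{f=-\infty\}\cup\{y\}$. This set lies in a compact analytic set, and Theorem \ref{fill} is proved.
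\end{proof}

\section{Proof of Theorems \ref{cup} and \ref{main}}

For resolutions of isolated singularities, the next lemma is a case of the purity theorem used in \cite{DH}. We do not know that $E$ can be contracted, so we give a direct proof in the manner of Zariski's lemma.

\begin{lemma}\label{pur}
Let $(U,\alpha)$ be a K\"ahler manifold of dimension $n\ge3$. Let $D_1,\dots,D_r$ be the components of a simple normal crossing divisor, and suppose that
\begin{equation}\label{rel}
[\alpha]+\sum_im_i[D_i]=0\quad\text{in }H^2(U,\R),\qquad m_i>0.
\end{equation}
If $D=\bigcup_{i\in I}D_i$ is compact, then $H^q(U,\C)\to H^q(U\setminus D,\C)$ is onto for $q=1,2$.
\end{lemma}

\begin{proof}
Write $D_{ij}$ and $D_{ijk}$ for the double and triple intersections. Consider the Leray spectral sequence of the inclusion $U\setminus D\subset U$, whose differentials $d_2$ are alternating sums of Gysin maps \cite[Sections 3.1, 3.2]{De}. It shows that it suffices to prove the injectivity of
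\[\bigoplus_{i\in I}H^p(D_i)\to H^{p+2}(U)\quad(p=0,1),\qquad\bigoplus_{i<j,\ i,j\in I}H^0(D_{ij})\to\bigoplus_{i\in I}H^2(D_i).\]

Let $(m_ix_i)$ lie in the kernel of the first map, and put $x_j:=0$ for $j\notin I$. Restricting to $D_i$ with $i\in I$, and using \eqref{rel}, we obtain
\[x_i\cup[\alpha]+\sum_{j\ne i}m_j\,\iota_*\big((x_i-x_j)|_{D_{ij}}\big)=0,\]
where $\iota:D_{ij}\to D_i$ is the inclusion. These equations respect Hodge types. So for $p=1$ we may assume, after conjugating if necessary, that the $x_i$ are holomorphic $1$-forms. Multiply by $m_i\bar x_i\wedge\alpha^{n-2-p}$, integrate over $D_i$ and sum over $i$. This gives
\[\sum_im_i\int_{D_i}x_i\wedge\bar x_i\wedge\alpha^{n-1-p}+\sum_{i<j}m_im_j\int_{D_{ij}}(x_i-x_j)\wedge(\bar x_i-\bar x_j)\wedge\alpha^{n-2-p}=0.\]
After multiplication by $(\sqrt{-1})^p$, all the terms are non-negative. Hence every $x_i$ vanishes.

An element of the kernel of the second map is a family $(m_im_jx_{ij})$, where $x_{ij}=-x_{ji}$ is a locally constant function on $D_{ij}$. It satisfies $\sum_jm_j\iota_*x_{ij}=0$ in $H^2(D_i)$ for all $i\in I$. Put $x_{ij}:=0$ unless both indices lie in $I$. Let $B$ be a component of $D_{ij}$ with $i,j\in I$. Restrict the relations for $i$ and for $j$ to $B$, subtract them, and use \eqref{rel}. Integrating against $\alpha^{n-3}$ yields
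\[\int_Bx_{ij}\,\alpha^{n-2}+\sum_{k\ne i,j}m_k\int_{B\cap D_k}(x_{ij}+x_{jk}+x_{ki})\,\alpha^{n-3}=0.\]
Multiply by $m_im_jx_{ij}|_B$, and sum over $i<j$ and $B$:
\[\sum_{i<j}m_im_j\int_{D_{ij}}x_{ij}^2\,\alpha^{n-2}+\sum_{i<j<k}m_im_jm_k\int_{D_{ijk}}(x_{ij}+x_{jk}+x_{ki})^2\,\alpha^{n-3}=0.\]
We may take the $x_{ij}$ real, so they all vanish.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cup}]
Choose $a>c$ with $E\subset Y_{<a}$, and let $U:=Y_{<a+1}$. Take a function $f$ as in (c) near the closure of $U$. Let $\pi:U'\to U$ be a composition of blow-ups which resolves the singularities of $f$ and makes $\pi^{-1}(E)$ a divisor, with all the divisors involved having simple normal crossings.

The exact current $\ddc(f\circ\pi)$ is the sum of an effective real divisor and a smooth form dominating a positive multiple of $\pi^*\omega_Y$. From the class of this form, subtract suitable small multiples of the exceptional divisors, and then a still smaller multiple of $\pi^{-1}(E)$. We get a K\"ahler class satisfying \eqref{rel}, and every component of $\pi^{-1}(E)$ occurs among the $D_i$. By Lemma \ref{pur}, classes of degree $1$ or $2$ on $U'\setminus\pi^{-1}(E)$ extend to $U'$. Since $\pi_*\pi^*$ is the identity, classes of degree $1$ or $2$ on $U\setminus E$ extend to $U$.

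Pull each $a_i$ back to $\hat X$, and push it forward to $Y\setminus E$ by the proper map in (b). Then extend the result from $U\setminus E$ to a class $\tilde a_i$ on $U$. By (a), the classes $\tilde a_i$ and $a_i$ have the same restriction to $\Sigma_a$. Therefore
\[\int_M[\theta]\cup a_1\cup\dots\cup a_m=-\ell\int_{\Sigma_a}\tilde a_1\cup\dots\cup\tilde a_m.\]
The right-hand side vanishes, because $\Sigma_a$ bounds the compact domain $Y_{\le a}$ in $U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $M$ is homotopy equivalent to a compact K\"ahler manifold. If $n=2$, then $b_1(M)$ is even, so $M$ admits a K\"ahler metric (see \cite{La}). By Vaisman's theorem \cite{V} the form $\theta$ is then exact, a contradiction. Assume from now on that $n\ge3$.

By a theorem of Wang \cite{W}, the cohomology jump loci of rank one local systems on a compact K\"ahler manifold are finite unions of torsion translates of algebraic subtori. These loci are homotopy invariants. A torsion translate of a subtorus which contains a positive real character is the subtorus itself. Hence each set
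\[\{[\theta']\in H^1(M,\R)\ :\ \dim H^q(M,\d_{\theta'})\ge m\}\]
is a finite union of rational linear subspaces. Let $\mathcal V$ be the smallest rational subspace containing $[\theta]$. Any of these sets which contains $[\theta]$ contains $\mathcal V$. It follows that
\begin{equation}\label{const}
\dim H^q(M,\d_{\theta'})\ \text{ is constant for $[\theta']\in\mathcal V$ near $[\theta]$, for every $q$.}
\end{equation}

Suppose first that the rank is one. By \eqref{les}, the dimension of $H^2(M,\d_{t\theta})$ equals the rank of the $\R[\gamma^{\pm1}]$-module $H^2_c(X,\R)$ for all but finitely many real $t$. It is strictly larger whenever $\rho^t$ is an eigenvalue on $H^3_c(X,\R)$. So by \eqref{const}, $\rho$ is not such an eigenvalue. Theorem \ref{cup} then gives $[\theta]\cup a\cup b^{n-1}=0$ for all $a\in H^1(M,\R)$ and $b\in H^2(M,\R)$. Taking for $b$ the image of a K\"ahler class, we contradict the hard Lefschetz theorem.

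Suppose next that $H^2(M,L)=0$. Represent $\mathcal V$ by a linear space of closed forms containing $\theta$. By \eqref{const} and Hodge theory, the orthogonal projection $\Omega_{\theta'}$ of $\Omega$ onto $\ker\d_{\theta'}$ converges smoothly to $\Omega$ as $\theta'\to\theta$ in $\mathcal V$. The form $\Omega_{\theta'}^{0,2}$ tends to zero, and it is closed for $\db_{\theta'}:=\db-(\theta')^{0,1}\wedge$. The Laplacian of $\db_{\theta'}$ on $(0,2)$-forms is invertible at $\theta$, hence uniformly invertible nearby. Thus $\Omega_{\theta'}^{0,2}=\db_{\theta'}\xi$ with $\xi\to0$ smoothly. For $\theta'$ near $\theta$, the form $\Omega_{\theta'}-\d_{\theta'}(\xi+\bar\xi)$ is therefore an lcK form with Lee form $\theta'$. Choosing $[\theta']$ rational brings us back to rank one.

Finally, suppose that $t\theta$ is a Lee form for a sequence of numbers $t\ne1$ converging to $1$. By Lemma \ref{van}, $H^2(M,L^t)=0$ for one of them, and the previous case applies.
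\end{proof}

\section{Final remark}

By Theorem \ref{main}, a counterexample to Vaisman's conjecture would have to be rigid in several ways at once. Each of its Lee classes would have rank at least two, would be isolated among the Lee classes on its own ray, and would satisfy $H^2(M,L)\ne0$. The last proof still deforms $\Omega$ to locally conformally symplectic forms of rank one which tame $J$. We do not know whether these forms can be chosen of type $(1,1)$, as the construction of admissible bundles requires.

\end{document}
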